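\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\pr}{pr}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\mi{\mathfrak{m}}
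\def\fn{\mathfrak{n}}
\def\fI{\mathfrak{I}}
\def\HH{\mathrm{H}}

\begin{document}

\title{Invariants of isolated hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that finitely many relative invariants of the group of coordinate changes classify, up to right equivalence, all isolated hypersurface singularities with a given Milnor number. It follows that these singularities have a quasi-projective moduli space, and that there is an invariant-theoretic Mather--Yau theorem with no homogeneity assumption.
\end{abstract}

\maketitle

\section{Introduction}

This paper classifies isolated hypersurface singularities by invariants, in the way that classical invariant theory classifies smooth projective hypersurfaces. Once the number of variables and the Milnor number are fixed, finitely many invariants decide whether two functions differ by a change of coordinates. As applications, we obtain a quasi-projective moduli space of singularities and an invariant-theoretic form of the Mather--Yau theorem for all of them.

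Our model is the homogeneous case. Forms of degree $d\geq 3$ with non-zero discriminant are stable in the sense of Geometric Invariant Theory. Two such forms are therefore linearly equivalent exactly when finitely many $\SL(n)$-invariants of equal degrees take proportional values on them. Fedorchuk and Isaev \cite{FI} proved that one may use instead the invariants of the associated form, which is read off from the Milnor algebra. Both statements depend on the reductivity of $\SL(n)$.

For general singularities the relevant group is not reductive. Let $\cO=\CC[[x_1,\dots,x_n]]$, with maximal ideal $\mi$. A series $f\in\mi^2$ has Jacobian ideal $J_f$, Milnor algebra $\cA_f=\cO/J_f$, and Milnor number $\mu(f)=\dim \cA_f$. Two series are \emph{right equivalent} if an automorphism of $\cO$ takes one to the other. Fix $\mu$ and put
\[
k:=2\mu,\qquad X:=\{f\in \mi^2/\mi^{k+1}\mid \mu(f)=\mu\},\qquad G:=\Aut(\cO/\mi^{k+1}).
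\]
We regard $X$ as a reduced quasi-affine variety of polynomials. By finite determinacy, the $G$-orbits in $X$ are the right equivalence classes of singularities with Milnor number $\mu$. For $\phi\in G$, let $\det\phi$ be its Jacobian determinant at the origin. A \emph{relative invariant of weight $w$} is a regular function $\fI$ on $X$ such that
\[
\fI(\phi(f))=(\det\phi)^w\,\fI(f)\qquad\text{for all }\phi\in G.
\]
On forms, this is the classical transformation rule. Our main result is:

\begin{theorem}[{Theorem \ref{T:invariants}}]\label{T:intro}
For all $n$ and $\mu$ there are relative invariants $\fI_0,\dots,\fI_N$ of the same positive weight, defined over $\QQ$ and with no common zero, such that $f,g\in X$ are right equivalent if and only if
\[
[\fI_0(f):\cdots:\fI_N(f)]=[\fI_0(g):\cdots:\fI_N(g)].
\]
The image of $X$ in $\PP^N$ is locally closed and is a geometric quotient of $X$ by $G$. In particular, isolated hypersurface singularities with Milnor number $\mu$ have a quasi-projective moduli space.
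\end{theorem}

The closest earlier result is due to Hertling, who constructed the quotient of $X$ by $G$ as a complex analytic space; see \cite[Theorem 13.15]{He} and \cite[Theorem 4.3]{He2}. Algebraic moduli spaces were known for special classes, notably for semi-quasihomogeneous singularities with a fixed principal part \cite{GHP}. Eastwood \cite{Ea} and Eastwood and Isaev \cite{EI} extracted invariants from the Milnor algebras of quasi-homogeneous singularities, and the system of invariants in \cite{FI} is complete for homogeneous ones. To our knowledge, neither the quasi-projectivity of Hertling's space nor the existence of enough invariants was known in general. Separated moduli spaces need not be quasi-projective \cite{Ko2}.

In place of reductivity we use the positivity of Hodge bundles, following the approach of Koll\'ar \cite{Ko} and Viehweg \cite{Vi} to moduli of varieties. Relative invariants are sections of powers of the line bundle $\lambda=\det(\mi/\mi^2)$ on the moduli space, so the task is to prove that $\lambda$ is ample. Hodge theory does not address this bundle directly. It gives positivity for the determinant $L$ of the Brieskorn lattice. We connect the two by showing that
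\[
L^{12}\otimes\lambda^{-\mu}
\]
carries a natural flat connection (Theorem \ref{T:flat}). This is an analogue for singularities of Mumford's relation between the Hodge class and $\kappa_1$ on the moduli of curves.

The Mather--Yau theorem \cite{MY} and its version for right equivalence \cite{Sc} say that a singularity is determined by a finite-dimensional algebra. Combining them with Theorem \ref{T:intro} gives:

\begin{theorem}[{Theorem \ref{T:MY}}]\label{T:MYintro}
The point $[\fI_0(f):\cdots:\fI_N(f)]$ is a complete invariant of the Milnor algebra $\cA_f$ together with the class of $f$ in it. For quasi-homogeneous singularities, of arbitrary weights, it is a complete invariant of the algebra $\cA_f$, and also of the hypersurface germ $f=0$.
\end{theorem}

Our invariants are regular functions on $X$. As in \cite{FI}, they may have poles where the Milnor number jumps. We give no formulas for them and no bound on their weight.

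\subsection*{Notation and conventions}
We work over $\CC$; other fields of characteristic zero are treated in Remark \ref{R:fields}. We assume $\mu\geq 2$, since $X$ is a single orbit for $\mu=1$. Duals are denoted by ${}^\vee$. If $S\subset \bar S$ is open, a \emph{$\QQ$-extension} of a line bundle on $S$ is an extension of one of its positive powers to $\bar S$, considered up to passing to further powers.

\subsection*{Roadmap of the paper}
Section \ref{S:stack} constructs the moduli stack, recalls Brieskorn lattices, and states the ampleness theorem (Theorem \ref{T:ample}). Section \ref{S:flat} compares $L$ with $\lambda$, and Section \ref{S:criterion} proves a general ampleness criterion. Theorem \ref{T:ample} is proved in Section \ref{S:proof}. Section \ref{S:MY} deduces the results stated above.

\section{Milnor algebras and Brieskorn lattices}\label{S:stack}

\subsection{Milnor algebras in families}
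For $f\in X$ we have $\mi^\mu\subset J_f$, and so $\mi^{k+1}\subset \mi J_f^2$. The algebras $\cO/J_f$ and $\cO/J_f^2$ have dimensions $\mu$ and $(n+1)\mu$. Since $X$ is reduced, they form $G$-equivariant vector bundles on $X$. We write $\cA=\cO_X\oplus\fn$ for the first one, where $\fn$ is the bundle of maximal ideals.

The spaces $\Omega_f:=\Omega^n/df\wedge\Omega^{n-1}$ form an equivariant bundle $\Omega$. It is an invertible $\cA$-module, and the Grothendieck residue pairing gives the second of the isomorphisms
\begin{equation}\label{E:residue}
\Omega/\fn\Omega\simeq\lambda,\qquad \Omega\otimes_{\cA}\Omega\simeq\cA^\vee .
\end{equation}

Let $G_J\to X$ be the group scheme whose fiber at $f$ consists of the $\phi\in G$ with $\phi(x_i)\equiv x_i \bmod J_f$ for all $i$. Let $X'\to X$ have fiber $\{g\in f+J_f^2\mid J_g=J_f\}$. Both are open subsets of affine bundles over $X$. The next lemma is a form of the Mather--Tougeron argument.

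\begin{lemma}\label{L:mather}
\begin{enumerate}
\item The map $G_J\to X'$, $(\phi,f)\mapsto \phi(f)$, is smooth and surjective.
\item Let $R$ be a local ring and $f,g\in X(R)$. Every isomorphism $\cA_f\to\cA_g$ of augmented $R$-algebras is induced by an element of $G(R)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may check this on fibers over $X$. By Taylor's formula, $(G_J)_f$ acts on $X'_f$. At any $g\in X'_f$, the tangent space to the orbit is $J_fJ_g=J_f^2$. So all orbits are open. As $X'_f$ is irreducible, there is only one.

(2) Lift the images of $x_1,\dots,x_n$ to $\mi$. The lifts span $\mi/(\mi^2+J_g)$ over the residue field. After adding suitable elements of $J_g$, they form a basis of $\mi/\mi^2$.
\end{proof}

Let $K\to X$ be the kernel of the action of the stabilizer group scheme on $\cA$. It is the preimage in $G_J$ of the tautological section of $X'$. Hence $K$ is smooth over $X$.

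\begin{lemma}\label{L:stabilizer}
Let $f\in X$, and let $r$ be the rank of its Hessian matrix at the origin. Then $K_f$ has finite index in the stabilizer $G_f$. It is an extension of $\mathrm O(r)$ by a unipotent group, and $\det\phi$ is the determinant of the image of $\phi$ in $\mathrm O(r)$.
\end{lemma}
\begin{proof}
Let $\xi$ be a vector field with $\xi f\in\mi^{k+1}\subset J_f^2$. Then $\xi f=\eta f$ for a vector field $\eta$ with coefficients in $J_f$. The partial derivatives of $f$ form a regular sequence, so $\xi-\eta$ is a Koszul relation. Thus $\xi$ has coefficients in $J_f$, and $G_f$ and $K_f$ have the same Lie algebra.

The quadratic part of $f$ is a non-degenerate element of $\Sym^2U$, where $U=(J_f+\mi^2)/\mi^2$. The group $K_f$ preserves it and acts trivially on $(\mi/\mi^2)/U$. This gives a homomorphism $K_f\to \mathrm O(r)$, whose kernel consists of automorphisms with unipotent linear part. It is surjective by the splitting lemma.
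\end{proof}

It follows that $K^0:=K\cap\ker(\det)$ is open and closed in $K$ and has connected fibers. We define $\cM$ to be the rigidification of $[X/G]$ along $K^0$; see \cite[Theorem A.1]{AOV}. It is a reduced Deligne--Mumford stack of finite type with separated diagonal. The map $X\to\cM$ is smooth and surjective, the points of $\cM$ are the $G$-orbits, and the automorphism group of $f$ in $\cM$ is $G_f/K^0_f$.

The bundles $\cA$ and $\lambda$ descend to $\cM$. So does $\Omega$: an element of $K^0_f$ acts on $\Omega_f$ by a unit of $\cA_f$ with constant term $1$, and the square of this unit is $1$ by \eqref{E:residue}.

\subsection{Brieskorn lattices}\label{SS:brieskorn}
Let $B$ be a complex manifold and let $F$ be a holomorphic function on an open subset of $\CC^n\times B$. Suppose that its relative critical scheme $C$ is finite of degree $\mu$ over $B$. Write $\Omega^p$ for the sheaf on $B$ of relative $p$-forms defined near $C$, and put
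\[
\cH:=\Omega^n[[z]]\big/(z\,d-dF\wedge)\,\Omega^{n-1}[[z]].
\]
This is the completed Brieskorn lattice. It is locally free of rank $\mu$ over $\cO_B[[z]]$, it commutes with base change, and it is the direct sum of contributions from the connected components of $C$. We have $\cH/z\cH=\Omega_F$. The formula
\[
\nabla_\xi[\omega]=[\xi\omega-z^{-1}\xi(F)\,\omega]
\]
defines the flat Gauss--Manin connection on $\cH[z^{-1}]$ along $B$. All of this is independent of the fiber coordinates.

Now let $S$ be a smooth variety and let $f\colon S\to X$ be a family, taken near its critical section $0\times S$. We use the following facts; see \cite{SS,Va,Sa1,Sa2} and \cite[Chapters 10 and 12]{He}. We index the $V$-filtration so that the spectral numbers lie in $(0,n)$.

\begin{enumerate}
\item[(B1)] The module $\cH[z^{-1}]$ has a decreasing $\nabla$-stable filtration $V$ with $zV^{>\beta}=V^{>\beta+1}$ and
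\[
V^{>n}\subset z\cH\subset\cH\subset V^{>0}.
\]
The quotient $H:=V^{>0}/V^{>1}$ is the flat bundle attached to the local system $H_\ZZ$ of vanishing cohomology. The canonical splitting of $V$ into generalized eigenspaces gives a flat isomorphism $V^{>0}/V^{>n}\simeq H^{\oplus n}$.

\item[(B2)] The sheaf $E:=\cH/V^{>n}$ is a subbundle of $H^{\oplus n}$. We have $\gr_VE\simeq\bigoplus_{p=0}^{n-1}\cF^p$, where $\cF^\bullet$ is the Hodge filtration of $H$, with $\cF^0=H$ and $\cF^n=0$. The weight filtration $W$ is flat, and each $\gr^W_wH$ is a polarizable variation of rational Hodge structure.

\item[(B3)] Give $H$ Deligne's algebraic structure, the one with regular singularities. Then $E\subset H^{\oplus n}$ and the surjection $E\to\Omega$ are algebraic.
\end{enumerate}

We recall why (B3) holds. Remove from $\mathbb A^n\times S$ the components of the relative critical locus other than $0\times S$. On what remains, let $\mathcal B=\cO[\partial_t]\delta(t-f)$, with its Kashiwara--Malgrange filtration. The quotient $V^{>-n}\mathcal B/V^{>0}\mathcal B$ is a direct sum of vanishing cycle modules. It is therefore an algebraic regular holonomic $\mathcal D$-module \cite{Ka,Sa3}, and it is supported on $0\times S$. The $V$-filtration commutes with the local direct image, so the corresponding regular $\mathcal D_S$-module is $V^{>-n}/V^{>0}\simeq H^{\oplus n}$. For an algebraic relative form $\omega$, the element $\omega\,\partial_t^n\delta$ gives an algebraic section of this module, namely $z^{-n}[\omega]$. The classes $[\omega]$ and their multiples by powers of $z$ generate $E$, and (B3) follows.

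We set
\begin{equation}\label{E:L}
L:=\det E\simeq\bigotimes_{p=0}^{n-1}\det\cF^p .
\end{equation}

\begin{lemma}\label{L:trivial}
Let $f$ have an isolated critical point. An automorphism $\phi$ of $\cO$ that fixes $f$, acts trivially on $\cA_f$, and has $\det\phi=1$ acts trivially on $\cH$.
\end{lemma}
\begin{proof}
As in Lemma \ref{L:stabilizer}, $\phi$ is the product of an element of $\mathrm{SO}(r)$ and an automorphism with unipotent linear part, both fixing $f$. So $\phi$ is a product of exponentials of formal vector fields $\xi$ with $\xi f=0$. The Lie derivative along such a field satisfies
\[
z[\mathcal L_\xi\omega]=z[d\iota_\xi\omega]=[df\wedge\iota_\xi\omega]=[\xi(f)\,\omega]=0,
\]
and $\cH$ has no $z$-torsion.
\end{proof}

By finite determinacy with parameters, an isomorphism in $\cM$ between two families is locally induced by a holomorphic family of coordinate changes. By Lemma \ref{L:trivial}, its effect on $\cH$ does not depend on the choice. Hence $H$, $E$ and $L$ are defined for every morphism $S\to\cM$ from a smooth variety, they commute with base change, and (B1)--(B3) hold for them.

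\subsection{The moduli space}
The next proposition is an algebraic version of Hertling's separation theorem \cite[Chapter 13]{He}. The use of the Gauss--Manin connection for this purpose is his idea.

\begin{prop}\label{P:separated}
The stack $\cM$ is separated.
\end{prop}
\begin{proof}
We check the valuative criterion on curves. After a base change, we are given a smooth curve $S$, a point $s\in S$, families $f,g\colon S\to X$, and $\phi\colon S\setminus s\to G$ with $\phi(f)=g$. Let $R$ be the completed local ring at $s$, with fraction field $R'$. We must show that $\phi\in G(R)\,K^0(R')$.

On a punctured disc about $s$, $\phi$ induces a flat isomorphism $H_f\to H_g$. It extends across $s$, because both local systems are trivial on the disc. The resulting isomorphism $H_f^{\oplus n}\to H_g^{\oplus n}$ commutes with $z$. It takes the subbundle $E_f$ to $E_g$ away from $s$, hence also at $s$. So $\phi$ induces an isomorphism $\Omega_f\to\Omega_g$ over $R$. Since $\cA$ is a subbundle of $\operatorname{End}(\Omega)$, it also induces an isomorphism $\cA_f\to\cA_g$ over $R$.

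By Lemma \ref{L:mather}(2), we may now assume that $J_f=J_g=:J$ and $\phi\in G_J(R')$. Then $g-f\in J^2$ over $R'$. The same holds over $R$, because $\cO/J^2$ is a free $R$-module. By Lemma \ref{L:mather}(1) and Hensel's lemma, we may further assume that $f=g$ and $\phi\in K(R')$.

If $\det\phi=1$, we are done. Otherwise the general member of the family has multiplicity $2$. Multiplicity is constant in $\mu$-constant families \cite{FP}, so $f_s$ has multiplicity $2$ too. Then $K_{f_s}$ has an element of determinant $-1$, and this element lifts to $K(R)$ by smoothness. Multiplying by it reduces us to the case $\det\phi=1$.
\end{proof}

By the Keel--Mori theorem \cite{KM}, $\cM$ has a coarse moduli space $M$, which is a separated algebraic space of finite type. The map $X\to M$ is a geometric quotient. For sufficiently divisible $w$, the bundle $\lambda^w$ descends to $M$, and its sections are the relative invariants of weight $w$. Our principal result is:

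\begin{theorem}\label{T:ample}
The space $M$ is a quasi-projective scheme, and $\lambda$ is ample on it.
\end{theorem}

\section{Comparison of the Hodge bundle with \texorpdfstring{$\lambda$}{lambda}}\label{S:flat}

\begin{theorem}\label{T:flat}
For every morphism $S\to\cM$ from a smooth variety, the line bundle $\cN:=L^{12}\otimes\lambda^{-\mu}$ has a flat holomorphic connection, compatible with base change.
\end{theorem}

The proof passes to Morse deformations of the family. The one-form $\omega$ below is modelled on the differential of the genus one $G$-function of Dubrovin--Zhang \cite{DZ} and Givental \cite{Gi}. For the Frobenius manifold of a singularity, the regularity of that function along the caustic is due to Givental and Hertling; see \cite[Chapter 14]{He}. A transformation law for it is in \cite{St}. We need a version for arbitrary frames of $\cH$, and we derive it directly.

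Let $F$ be as in \S\ref{SS:brieskorn}. Assume that it is \emph{versal}, meaning that $\xi\mapsto\xi(F)$ maps the tangent sheaf of $B$ onto the direct image of $\cO_C$. Choose locally a frame $e=(e_1,\dots,e_\mu)$ of $\cH$ over $\cO_B[[z]]$, and write
\[
\nabla e=e\,\Gamma,\qquad \Gamma=z^{-1}\Gamma_{-1}+\Gamma_0+z\Gamma_1+\cdots .
\]
Choose also a generator $\nu=g\,dx$ of the $\cO_C$-module $\Omega_F$. Let $h_\nu\in\cO_B$ be the norm of $g^{-2}\det(\partial_i\partial_jF)\in\cO_C$. It is independent of the fiber coordinates, and it vanishes exactly where $F$ is not Morse.

Where $F$ is Morse, there are coordinates $y$ at the $i$-th critical point in which $F=u_i+\frac12\sum y_j^2$. The class $\epsilon_i=[dy_1\wedge\dots\wedge dy_n]$ is well defined up to sign, by Lemma \ref{L:trivial}. It satisfies $\nabla\epsilon_i=-z^{-1}du_i\,\epsilon_i$. Let $u=\operatorname{diag}(u_1,\dots,u_\mu)$, write
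\[
\epsilon=e\,R,\qquad R=R_0+zR_1+\cdots,
\]
and define a one-form on the Morse locus by
\[
\omega(e,\nu):=\tr(R_0^{-1}R_1\,du)+\tfrac1{24}\,d\log h_\nu .
\]
It does not depend on the order or the signs of the $\epsilon_i$.

\begin{lemma}\label{L:omega}
The form $\omega(e,\nu)$ extends holomorphically to $B$. If $e=e'T$ with $T=T_0+zT_1+\cdots$, and $g$ is a unit of $\cO_C$, then
\begin{align}
\omega(e',g\nu)&=\omega(e,\nu)-\tr(T_0^{-1}T_1\Gamma_{-1})-\tfrac1{12}\,d\log\Nm(g),\label{E:change}\\
d\omega(e,\nu)&=\tr(\Gamma_1\wedge\Gamma_{-1}).\label{E:domega}
\end{align}
\end{lemma}
\begin{proof}
On the Morse locus we have
\[
\Gamma=-z^{-1}R\,du\,R^{-1}-dR\,R^{-1},
\]
and so $\Gamma_{-1}=-R_0\,du\,R_0^{-1}$. Passing from $e$ to $e'$ replaces $R$ by $TR$. This adds $R_0^{-1}T_0^{-1}T_1R_0$ to $R_0^{-1}R_1$, which gives \eqref{E:change}.

Neither side of \eqref{E:domega} changes under a change of frame that is independent of $z$. So we may assume $R_0=1$. Then $\Gamma_{-1}=-du$ and
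\[
\Gamma_1=-dR_1-[R_2,du]+R_1\,du\,R_1-du\,R_1^2 .
\]
Since $du$ is diagonal, $\tr(Z\,du\wedge du)$ and $\tr(du\,Z\wedge du)$ vanish for every matrix $Z$ of functions. Also
\[
\tr(R_1\,du\,R_1\wedge du)=\sum_{i,j}(R_1)_{ij}(R_1)_{ji}\,du_j\wedge du_i=0
\]
by symmetry. What remains is $\tr(\Gamma_1\wedge\Gamma_{-1})=\tr(dR_1\wedge du)$, which is \eqref{E:domega}.

By \eqref{E:change}, holomorphy may be checked for any one local choice of $e$ and $\nu$. By Hartogs' theorem, it may be checked outside codimension two. As $F$ is versal, we may therefore assume that there is one critical point of type $A_2$ and that the others are Morse. With frames adapted to the direct sum decomposition of $\cH$, the Morse points contribute holomorphic terms. Near the remaining point,
\[
F=\tfrac13x^3-ax+b+\tfrac12\textstyle\sum y_j^2
\]
in suitable fiber coordinates, where $a$ and $b$ are functions on $B$. Take $\nu=dx\wedge dy$ and $e=([\nu],[x\nu])$.

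Let $x_0=\pm\sqrt a$ be one of the two critical points, and put $h=2x_0$. Consider the polynomial $\varphi=\varphi_0+\varphi_1(x-x_0)$. By the stationary phase formula, the component of $[\varphi\nu]$ at $x_0$ is
\[
h^{-1/2}\Bigl(\varphi_0+z\bigl(\tfrac56h^{-3}\varphi_0-h^{-2}\varphi_1\bigr)+O(z^2)\Bigr)\epsilon_{x_0}.
\]
Apply this to the polynomial that is $1$ at $x_0$ and $0$ at $-x_0$, so that $\varphi_0=1$ and $\varphi_1=h^{-1}$. Since $e=\epsilon\,(1-zR_0^{-1}R_1+\cdots)R_0^{-1}$, the corresponding diagonal entry of $R_0^{-1}R_1$ is $\frac16h^{-3}=1/(48x_0^3)$. The critical value has differential $db-x_0\,da$. Hence
\[
\tr(R_0^{-1}R_1\,du)=\sum_{x_0=\pm\sqrt a}\frac{db-x_0\,da}{48x_0^3}=-\frac{1}{24}\,\frac{da}{a}.
\]
On the other hand, $h_\nu=-4a$. The two poles cancel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:flat}]
We work locally, with a family $f\colon S\to X$, a frame $e$ of $\cH$, and a generator $\nu$ of $\Omega$. Extend $f$ to a versal $F$ over a neighborhood $B$ of $S\times 0$ in $S\times\CC^m$. Extend $e$ and $\nu$ as well, and restrict $\omega(e,\nu)$ to $S$.

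By \eqref{E:change}, the restriction does not depend on how $e$ and $\nu$ are extended. It does not depend on $F$ either. Indeed, two choices $F_1$ and $F_2$ are both restrictions of $F_1+F_2-f$, and $\omega$ commutes with pullback on Morse loci. So we obtain a one-form $\omega(e,\nu)$ on $S$ that is invariant under coordinate changes and compatible with base change. It satisfies \eqref{E:change} and \eqref{E:domega}, where now $\Nm(g)=g(0)^\mu$.

Let $\pi_e\colon\cH[z^{-1}]\to\cH$ be the projection that discards negative powers of $z$ in the frame $e$. Then $\pi_e\nabla$ is a connection on the $\cO_S$-module $\cH$. It preserves $V^{>n}$ by (B1), so it induces connections on $E$ and on $L$. Call the latter $\nabla^e$.

For a section $\sigma=e\,v(z)$ of $\cH$, we have $(1-\pi_e)\nabla\sigma=z^{-1}e\,\Gamma_{-1}v(0)$. Therefore, if $e=e'T$,
\begin{align*}
(\pi_{e'}\nabla-\pi_e\nabla)\,\sigma&=e'\,(T_1+zT_2+\cdots)\,\Gamma_{-1}v(0),\\
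(\pi_e\nabla)^2\sigma=-\pi_e\nabla(1-\pi_e)\nabla\sigma&=-e\,(\Gamma_1+z\Gamma_2+\cdots)\wedge\Gamma_{-1}v(0).
\end{align*}
Both operators kill $z\cH$. Their traces on $E$ can thus be computed on $\cH/z\cH$. We find that
\[
\nabla^{e'}=\nabla^e+\tr(T_0^{-1}T_1\Gamma_{-1}),
\]
and that $\nabla^e$ has curvature $-\tr(\Gamma_1\wedge\Gamma_{-1})$. By \eqref{E:change} and \eqref{E:domega}, the connection $\nabla^e+\omega(e,\nu)$ on $L$ is independent of $e$ and is flat.

Replacing $\nu$ by $g\nu$ changes this connection by $-\frac{\mu}{12}\,d\log g(0)$. The flat connection on $\lambda$ for which the image of $\nu$ is horizontal changes by $-d\log g(0)$. So the induced flat connection on $L^{12}\otimes\lambda^{-\mu}$ is independent of all choices, and it is defined globally.
\end{proof}

\section{A criterion for ampleness}\label{S:criterion}

Let $Y$ be a separated algebraic space of finite type over $\CC$. A \emph{curve in $Y$} is a proper morphism $C\to Y$ from a smooth connected curve. We write $\bar C$ for the smooth completion of $C$.

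The following is a variant of the criterion of Bakker, Brunebarbe and Tsimerman \cite[\S5]{BBT}. They assume that extensions are given on all log smooth compactifications, whereas ours will exist only after blowing up the boundary. We therefore include a proof, which follows their strategy.

\begin{prop}\label{P:criterion}
Let $\Lambda$ be a line bundle on $Y$. Suppose that for each curve $C$ in $Y$ we are given a $\QQ$-extension $\Lambda_{\bar C}$ of $\Lambda|_C$, compatibly with finite covers of curves. Suppose also that for each integral closed subspace $Z\subset Y$ of positive dimension there are
\begin{enumerate}
\item a smooth projective variety $\bar S$ and a proper, surjective, generically finite morphism $S\to Z$ from an open subset $S\subset\bar S$;
\item a nef and big $\QQ$-extension of $\Lambda|_S$ to $\bar S$ that induces $\Lambda_{\bar C}$ for every curve $C$ in $S$.
\end{enumerate}
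Then $Y$ is a scheme and $\Lambda$ is ample.
\end{prop}

\begin{proof}
We call a section $s$ of a positive power of $\Lambda$ on a closed subspace $Y'\subset Y$ \emph{small} if, for every curve $C$ in $Y'$, it vanishes at all points of $\bar C\setminus C$ with respect to $\Lambda_{\bar C}$. Powers of $\Lambda$ are taken sufficiently divisible whenever necessary.

\smallskip
\emph{Step 1: birational models.} Fix $Z$. Let $\bar S'\to\bar S$ be a normal projective model of the Galois closure of $\CC(S)/\CC(Z)$ on which the Galois group acts. The preimage $S'$ of $S$ is proper over $Z$. It is therefore the domain of definition of $\bar S'\dashrightarrow Z$, and so it is Galois-stable. The pulled-back extension is determined by its restrictions to curves, so it is Galois-invariant. Taking quotients, we obtain a normal projective variety $T$, an open subset $T^\circ$, and a proper birational map $\pi\colon T^\circ\to Z$. We also obtain a nef and big $\QQ$-extension $\Lambda_T$ that induces the given extensions on curves.

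We claim that for each non-zero ideal $\cI\subset\cO_Z$ there is an effective Cartier divisor $\Delta$ on $T$, with support containing $T\setminus T^\circ$, such that
\begin{equation}\label{E:Delta}
\pi_*\cO_{T^\circ}(-\Delta)\subset\cI,\qquad \HH^1\bigl(T,\Lambda_T^m(-\Delta)\bigr)=0\quad\text{for }m\gg0 .
\end{equation}
Let $\mathcal J$ be the product of $\cI$ and the conductor of $\cO_Z\subset\pi_*\cO_{T^\circ}$. The module $\bigoplus_j\pi_*(\mathcal J^j\cO_{T^\circ})$ is finitely generated over the Rees algebra of $\mathcal J$. So for large $j$ we have $\pi_*(\mathcal J^j\cO_{T^\circ})\subset\mathcal J\pi_*\cO_{T^\circ}\subset\cI$. Choose an effective Cartier divisor $B$ containing $T\setminus T^\circ$ and the subscheme defined by $\mathcal J^j\cO_{T^\circ}$. Write $\Lambda_T^a\simeq A(D)$ with $A$ ample and $D$ effective, and take $\Delta=B+lD$ with $l\gg0$. Then
\[
\Lambda_T^m(-\Delta)\simeq A^l(-B)\otimes\Lambda_T^{m-al},
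\]
and Fujita's vanishing theorem \cite[Theorem 1.4.35]{La} gives \eqref{E:Delta}.

\smallskip
\emph{Step 2: extension over the boundary.} Let $\Sigma\subset T$ be a closed subscheme and let $\Sigma^\circ=\Sigma\cap T^\circ$. Let $s$ be a section on $\Sigma^\circ$ that vanishes at infinity along every curve. We claim that a power of $s$ extends to a section of the corresponding power of $\Lambda_T$ on $\Sigma$ that vanishes on $\Sigma\setminus\Sigma^\circ$.

Locally on $\Sigma$, regard $s$ as a function. Let $\Sigma'$ be the scheme-theoretic closure of its graph in $\Sigma\times\PP^1$. Over $\Sigma\setminus\Sigma^\circ$, all points of $\Sigma'$ lie in $\Sigma\times0$. So $\Sigma'$ is finite over $\Sigma$, and $s$ lies in the radical of $\mathfrak b\cO_{\Sigma'}$, where $\mathfrak b$ is the ideal of $\Sigma\setminus\Sigma^\circ$. A power of $\mathfrak b$ kills the cokernel of $\cO_\Sigma\to\cO_{\Sigma'}$. Hence, for any $c$, all high powers of $s$ extend to sections of $\mathfrak b^c$. For large $c$ these extensions are unique by the Artin--Rees lemma, so they glue.

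\smallskip
\emph{Step 3: if $s$ is small on $Y'$, then its non-vanishing locus $Y'_s$ is affine.} We use Noetherian induction; the case of dimension zero is clear. By Serre's criterion and d\'evissage \cite[Chapter III]{Kn}, it suffices to show that $\HH^1(Z_s,\cI)=0$ for a non-zero ideal $\cI$ on an integral subspace $Z\subset Y'$.

Take $\Delta$ as in \eqref{E:Delta} and put $\cG=\pi_*\cO_{T^\circ}(-\Delta)$. By Step 2, a power of $s$ extends to a section of some $\Lambda_T^m$ on $T$, with non-vanishing locus $\pi^{-1}(Z_s)$. Therefore
\[
\HH^1(Z_s,\cG)\subset\HH^1\bigl(\pi^{-1}(Z_s),\cO(-\Delta)\bigr)=\varinjlim_i\HH^1\bigl(T,\Lambda_T^{mi}(-\Delta)\bigr)=0 .
\]
The sheaf $\cI/\cG$ is a module on a proper closed subspace of $Z$. So $\HH^1(Z_s,\cI/\cG)=0$ by induction, and the claim follows.

\smallskip
\emph{Step 4: if $s$ is small on $Y'_{\mathrm{red}}$, then a power of $s$ extends to $Y'$.} It suffices to lift a small section across a square-zero thickening. The obstruction is a class $\delta(s)$ in the first cohomology of a coherent sheaf, and $\delta(s^N)=Ns^{N-1}\delta(s)$. By Step 3, $\delta(s)$ vanishes on the non-vanishing locus of $s$. So it is killed by a power of $s$.

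\smallskip
\emph{Step 5: if $Y_0\subset Y'$ are reduced closed subspaces and $s$ is small on $Y_0$, then a power of $s$ extends to a small section on $Y'$.} We use Noetherian induction on $Y'$. Let $Z$ be a component of $Y'$ not contained in $Y_0$. If $Z$ is a point, we apply induction to the other components and extend by zero. Otherwise, let $\cI\subset\cO_{Y'}$ be the ideal of the union of $Y_0$ and the other components. We may regard $\cI$ as a non-zero ideal of $\cO_Z$.

Take $\Delta$ and $\cG\subset\cI$ as before. Then $\cG$ defines a closed subspace $Y''$ with $Y_0\subset Y''\subsetneq Y'$. By induction and Step 4, a power of $s$ extends to a small section $s''$ on $Y''$. Put $\Delta^\circ=\Delta\cap T^\circ$; it maps to $Y''$. By Step 2 and \eqref{E:Delta}, after replacing $s''$ by a power, its pullback to $\Delta^\circ$ extends to a section $\tilde s$ on $T$ that vanishes on $T\setminus T^\circ$.

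The surjection $\cO_{Y'}\to\cO_{Y''}$ and the map $\pi_*\cO_{T^\circ}\to\pi_*\cO_{\Delta^\circ}$ both have kernel $\cG$. Hence $s''$ and $\tilde s$ glue to a section on $Y'$. It is small, because every curve in $Y'$ either lies in $Y''$ or has a finite cover that lifts to $T^\circ$.

\smallskip
Finally, every section on a closed point $y\in Y$ is small. By Steps 4 and 5, there is a small section $s$ on $Y$ with $s(y)\neq0$. By Step 3, $Y_s$ is affine. These open sets cover $Y$, which proves the proposition.
\end{proof}

\section{Proof of ampleness}\label{S:proof}

We now prove Theorem \ref{T:ample}. We may work on one connected component of $\cM$, so that $E$ has constant rank $\rho$.

\subsection{Nef extensions}
A \emph{good pair} consists of a morphism $S\to\cM$ from a smooth connected variety on which $H_\ZZ/3H_\ZZ$ is trivial, together with a smooth projective compactification $\bar S$ whose boundary is a simple normal crossing divisor. The local monodromies of $H$ are quasi-unipotent by Borel's theorem. They are congruent to the identity modulo $3$, so they are unipotent.

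Consider vector bundles that, like $\cA$, $H$ and $E$, are defined for all smooth $S\to\cM$ and commute with base change. We call such a bundle \emph{semipositive} if it is equipped with a rule of the following kind. To each good pair, after suitable blow-ups in the boundary, the rule assigns a nef extension of the bundle to $\bar S$. The rule commutes with pullback along morphisms of good pairs.

Direct sums, tensor products, and symmetric and exterior powers of semipositive bundles are semipositive. So are quotient bundles. Indeed, a quotient on $S$ is a section over $S$ of a Grassmann bundle of the extension. After blowing up the boundary, this section extends uniquely to $\bar S$.

\begin{lemma}\label{L:hodge}
The bundles $L$ and $H^\vee\otimes L$ are semipositive.
\end{lemma}
\begin{proof}
Let $\bar H$ be Deligne's canonical extension. It is filtered by the canonical extensions of the $\gr^W_wH$. By Schmid's theorem \cite{Sch}, their Hodge filtrations extend to filtrations by subbundles $\bar\cF^p_w$. In view of \eqref{E:L}, the line bundle
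\[
\bar L:=\bigotimes_w\bigotimes_{p=0}^{n-1}\det\bar\cF^p_w
\]
extends $L$. Since the monodromies are unipotent, $\bar H$ and $\bar L$ commute with pullback.

For a polarizable variation with unipotent local monodromies, the extension of the smallest non-zero Hodge subbundle is nef; see \cite[Theorem 17]{Kaw} and \cite{FF}. Applying this to exterior powers, we see that $\det\bar\cF^p$ and $\det\bar\cF^{p+1}\otimes\gr^p_{\bar\cF}$ are nef for all $p$. This applies to each $\gr_w^WH$ and to its dual. The canonical extension of such a variation has numerically trivial determinant. So the determinants of its Hodge subbundles agree numerically with those for the dual variation, up to renumbering. It follows that $\bar L$ is nef and that $\bar H^\vee\otimes\bar L$ is an iterated extension of nef bundles.
\end{proof}

\begin{lemma}\label{L:N}
There is an integer $b$ such that, for $N:=(\det\cA)^{-1}\otimes L^b$, both $N$ and $\fn\otimes N$ are semipositive.
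\end{lemma}
\begin{proof}
By (B2) and (B3), $E^\vee\otimes L$ is a quotient of $(H^\vee\otimes L)^{\oplus n}$. Hence
\[
\textstyle\bigwedge^{\rho-1}(E^\vee\otimes L)\simeq E\otimes L^{\rho-2}
\]
is semipositive, and so is its quotient $\Omega\otimes L^{\rho-2}$. By \eqref{E:residue}, $\cA^\vee\otimes L^{2\rho-4}$ is a quotient of the tensor square of the last bundle. Its $(\mu-1)$-st exterior power is $\cA\otimes N$, with $b=(2\rho-4)(\mu-1)$. Finally, $\cA\otimes N=N\oplus(\fn\otimes N)$.
\end{proof}

\subsection{A Hilbert point of the singularity}
The Milnor algebra may have many automorphisms that do not come from symmetries of $f$. We remove them by remembering $f$ modulo $J_f^2$. This is the datum that defines a d-critical locus in the sense of Joyce \cite{Jo}.

Let $I\subset\Sym\fn$ be the kernel of $\Sym\fn\to\cA$, and put $\cA':=\Sym\fn/I^2$. Since $\cA$ is a complete intersection, $I/I^2$ is a locally free $\cA$-module of rank $\mu-1$. So $\cA'$ is a vector bundle of rank $\mu^2$. Let $\bar x_i\in\fn$ be the class of $x_i$, regarded as a linear element of $\Sym\fn$, and set
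\[
f':=f(\bar x_1,\dots,\bar x_n)\in\cA' .
\]
The partial derivatives of $f$ take values in $I$ at this point. Hence $f'$ does not change when the $\bar x_i$ are modified by elements of $I$. It is therefore independent of the coordinates, and it is a section of $\cA'$ on $\cM$.

Both $I$ and $I^2$ contain all elements of degree greater than $k$. We obtain a surjection
\begin{equation}\label{E:PQ}
P:=\Sym^{\leq k}\fn\oplus\bigl(\Sym^{\leq k}\fn\oplus\cO_\cM\bigr)\longrightarrow Q:=\cA\oplus\cA',
\end{equation}
where the last summand maps to $\cA'$ by $f'$. Let $q$ be the rank of $Q$.

\begin{lemma}\label{L:finite}
Let $f,g\in X$. There are only finitely many linear isomorphisms $\fn_f\to\fn_g$ that match the kernels of \eqref{E:PQ}. There are none unless $f$ and $g$ are right equivalent.
\end{lemma}
\begin{proof}
Such a map takes $I_f$ to $I_g$ and $f'$ to $g'$. In particular, it is the restriction of an algebra isomorphism $\cA_f\to\cA_g$. By Lemma \ref{L:mather}(2), after a coordinate change we may assume that $J_f=J_g=J$, that the map is the identity, and that $f'=g'$.

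A linear section $\fn\to\mi$ gives a homomorphism $\Sym\fn\to\cO$ that takes $I$ into $J$. Modulo $J^2$, it takes $f'$ to $f$ and $g'$ to $g$. Thus $f\equiv g\bmod J^2$. By Lemma \ref{L:mather}(1), an element of $G_J$ takes $f$ to $g$. So the original map is induced by a right equivalence. Finiteness follows from Lemma \ref{L:stabilizer}.
\end{proof}

\begin{lemma}\label{L:dets}
On $\cM$ we have $(\det\cA)^2\simeq\lambda^{-2\mu}$ and $\det Q\simeq(\det\cA)^{2\mu+1}\otimes\lambda^{-2\mu}$.
\end{lemma}
\begin{proof}
Since $\cM$ is reduced, the norm of an element of $\cA$ is the $\mu$-th power of its constant term. Comparing transition functions, we get
\[
\det\mathcal E\simeq(\det\cA)^j\otimes\det(\mathcal E/\fn\mathcal E)^\mu
\]
for every locally free $\cA$-module $\mathcal E$ of rank $j$. By \eqref{E:residue}, $\cA^\vee/\fn\cA^\vee\simeq\lambda^2$. Taking $\mathcal E=\cA^\vee$ gives the first formula.

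The adjunction formula reads $\cA^\vee\simeq\det_\cA(I/I^2)^{-1}\otimes\det\fn$. Hence $\det(I/\fn I)\simeq\det\cA\otimes\lambda^{-2}$. Taking $\mathcal E=I/I^2$ gives the second formula.
\end{proof}

\subsection{Bigness}
Take a good pair. Let $\bar N$ and $\bar\fn\otimes\bar N$ be the nef extensions from Lemma \ref{L:N}; this defines an extension $\bar\fn$ of $\fn$. Let $\bar P$ be the induced extension of $P$. After blowing up the boundary, let $\bar Q$ be the quotient of $\bar P$ that extends $Q$. Then $\bar P\otimes\bar N^k$ is nef, and hence so is
\[
\bar\Theta:=\det\bar Q\otimes\bar N^{kq}.
\]
The next argument is that of Koll\'ar's ampleness lemma \cite[\S3]{Ko}.

\begin{lemma}\label{L:big}
If $S\to M$ is generically finite onto its image, then $\bar\Theta$ is big.
\end{lemma}
\begin{proof}
Let $\mathcal V=\bar\fn^{\oplus(\mu-1)}\oplus\cO_{\bar S}$, and let $\PP\to\bar S$ be the bundle of lines in $\mathcal V$. It contains the frame bundle of $\fn$ over $S$ as a dense open subset. On $\PP$ there are tautological maps $\CC^{\mu-1}\otimes\cO(-1)\to\bar\fn$ and $\cO(-1)\to\cO$. They induce
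\[
P_0\otimes\cO(-k)\to\bar P\to\bar Q,
\]
where $P_0$ is the vector space built from $\CC^{\mu-1}$ in the same way as $P$ is built from $\fn$.

On the frame bundle the composition is surjective, and it defines a map to a Grassmannian of $P_0$. This map is generically finite by Lemma \ref{L:finite}. It is given by sections of $\det\bar Q\otimes\cO(kq)$, so that line bundle is big on $\PP$.

Let $D$ be an ample divisor on $\bar S$. For some $m>0$, the bundle $(\det\bar Q)^m\otimes\cO(mkq)\otimes\cO(-D)$ has a non-zero section. Pushing it down to $\bar S$ and twisting by $\bar N^{mkq}$, we get a non-zero map
\[
\Sym^{mkq}(\mathcal V\otimes\bar N)\longrightarrow\bar\Theta^m(-D).
\]
The source is nef, so the target is pseudo-effective. Hence $\bar\Theta$ is big.
\end{proof}

\subsection{End of the proof}
It remains to pass from $\bar\Theta$ to $\lambda$.

\begin{lemma}\label{L:flatext}
On every good pair, $\cN$ has a numerically trivial $\QQ$-extension $\bar\cN$, compatible with pullback.
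\end{lemma}
\begin{proof}
Fix once and for all a $\QQ$-linear map $\pr\colon\CC\to\QQ$ with $\pr(1)=1$. Choose any extension $\bar\cN_0$ of $\cN$. In a local frame of $\bar\cN_0$, the connection of Theorem \ref{T:flat} is given by a closed holomorphic one-form on the complement of the boundary. Let $2\pi\sqrt{-1}\,r_i$ be its period around the boundary component $D_i$. This number does not depend on the frame or on the point of $D_i$. Put
\[
\bar\cN:=\bar\cN_0\Bigl(\sum_i\pr(r_i)D_i\Bigr).
\]

Replacing $\bar\cN_0$ by $\bar\cN_0(D_i)$ lowers $r_i$ by one, so $\bar\cN$ is independent of $\bar\cN_0$. Under pullback the $r_i$ transform linearly, with the multiplicities of the $D_i$ as coefficients. So $\bar\cN$ commutes with pullback. On a curve, the residue theorem gives $\deg\bar\cN_0=-\sum r_i$, and hence $\deg\bar\cN=0$. The curves not contained in the boundary span the space of numerical classes of curves on $\bar S$. Thus $\bar\cN$ is numerically trivial.
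\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ample}]
Let $\Theta=\det Q\otimes N^{kq}$. By Lemma \ref{L:dets} and the isomorphism $L^{12}\simeq\lambda^\mu\otimes\cN$, for each $a\geq0$ there are integers $c$ and $c'$ such that
\[
(\Theta\otimes L^a)^{24}\simeq\lambda^{c}\otimes\cN^{c'},
\]
compatibly with base change. Increasing $a$ by one increases $c$ by $2\mu$. Fix $a$ so that $c>0$. On every good pair, after blowing up the boundary,
\[
(\bar\Theta\otimes\bar L^a)^{24}\otimes\bar\cN^{-c'}
\]
is a nef $\QQ$-extension of $\lambda^c$. It commutes with pullback. By Lemma \ref{L:big}, it is big when $S\to M$ is generically finite onto its image.

We apply Proposition \ref{P:criterion} to a power of $\lambda$ that descends to $M$. Every curve in $M$ has a finite cover that lifts to a good pair, and any two such lifts become isomorphic on a further finite cover. So our rule defines $\QQ$-extensions on all curves in $M$, compatibly with finite covers.

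Now let $Z\subset M$ be integral and closed. The stack $\cM$ admits a finite surjection from a scheme \cite[Theorem 2.7]{EHKV}. Take a component of the preimage of $Z$ that dominates $Z$. Apply Chow's lemma and resolution of singularities, and pass to a finite \'etale cover that trivializes $H_\ZZ/3H_\ZZ$. This gives a good pair for which $S\to Z$ is proper, surjective and generically finite. The extension constructed above is nef and big on it, and it induces the chosen extensions on curves.

Thus $M$ is a scheme and $\lambda$ is ample. Since $M$ is of finite type, it is quasi-projective.
\end{proof}

\section{Classification by invariants and the Mather--Yau theorem}\label{S:MY}

\begin{theorem}\label{T:invariants}
There are relative invariants $\fI_0,\dots,\fI_N$ of the same positive weight, defined over $\QQ$ and with no common zero, such that
\[
[\fI_0:\cdots:\fI_N]\colon X\to\PP^N
\]
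is the composition of the geometric quotient $X\to M$ with a locally closed immersion. In particular, its non-empty fibers are the right equivalence classes.
\end{theorem}
\begin{proof}
By Theorem \ref{T:ample}, finitely many sections of some $\lambda^w$ with $w>0$ define a locally closed immersion of $M$. These sections are relative invariants of weight $w$. The variety $X$, the group $G$ and the character $\det$ are defined over $\QQ$. So the space of relative invariants of weight $w$ is spanned by those defined over $\QQ$. Choose finitely many of the latter whose span contains the given sections. They also define an immersion.
\end{proof}

\begin{remark}\label{R:fields}
Since the invariants are defined over $\QQ$, the theorem holds over every algebraically closed field of characteristic zero, by the Lefschetz principle. Over an arbitrary field of characteristic zero, the same invariants decide equivalence over the algebraic closure. This is the notion of isomorphism used in \cite{FI}.
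\end{remark}

We call $f$ \emph{quasi-homogeneous} if it is weighted homogeneous, with positive weights, in some coordinate system. In that case $f\in J_f$, and $\cA_f$ coincides with the moduli (Tjurina) algebra.

\begin{theorem}\label{T:MY}
For $f,g\in X$, the following are equivalent:
\begin{enumerate}
\item $f$ and $g$ are right equivalent;
\item there is an algebra isomorphism $\cA_f\to\cA_g$ that takes the class of $f$ to the class of $g$;
\item $[\fI_0(f):\cdots:\fI_N(f)]=[\fI_0(g):\cdots:\fI_N(g)]$.
\end{enumerate}
If $f$ and $g$ are quasi-homogeneous, then these conditions are also equivalent to each of
\begin{enumerate}
\item[(4)] $\cA_f\simeq\cA_g$ as algebras;
\item[(5)] the hypersurface germs $f=0$ and $g=0$ are isomorphic.
\end{enumerate}
\end{theorem}
\begin{proof}
The equivalence of (1) and (2) is the Mather--Yau theorem for right equivalence; see \cite{Sc} and \cite[Theorem 2.28]{GLS}. The equivalence of (1) and (3) is Theorem \ref{T:invariants}.

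In the quasi-homogeneous case the classes of $f$ and $g$ are zero, so (2) and (4) coincide. Clearly (1) implies (5). Finally, (5) implies (4), because isomorphic germs have isomorphic moduli algebras.
\end{proof}

\begin{remark}
The point in (3) can be evaluated from the algebra. Suppose we are given the ideal $J=J_f$ and the class of $f$ in $\cO/J$. Consider the jets $g$ that have this class and whose partial derivatives lie in $J$. They form an affine space, found by solving linear equations. A general member has $J_g=J$, so it is right equivalent to $f$ by (2). The invariants may be evaluated on it.
\end{remark}

\begin{example}
Outside the quasi-homogeneous case, right equivalence cannot be replaced by isomorphism of hypersurface germs. Consider the family
\[
f_t=x^3+y^7+txy^5,
\]
in which every member has Milnor number $12$. We have $f_t(c^7x,c^3y)=c^{21}f_{ct}(x,y)$, so the germs $f_t=0$ with $t\neq0$ are all isomorphic. They are not isomorphic to the germ $f_0=0$, since their moduli algebras have dimension $11$ rather than $12$. Thus no continuous map from $X$ to a projective space has the isomorphism classes of hypersurface germs as its fibers.
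\end{example}

\end{document}
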